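\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathcal{P}_d}
\newcommand{\Sn}{\mathscr{S}_n}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Disc}{Disc}

\title[A Lefschetz theorem for periodic critical loci]{A Lefschetz theorem for periodic critical loci in moduli spaces of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Sn$ be the locus of polynomials of degree $d\geq3$ whose marked critical point has exact period $n$. For $d=3$ these are Milnor's curves. We show that, for large $n$, the locus $\Sn$ behaves like a general hyperplane section of parameter space, apart from one obstruction: the covers obtained by marking an iterated preimage of the critical point. For every hypersurface $B$ and all large $n$, we determine the image of the fundamental group of $\Sn\setminus B$ in that of the complement of $B$. This gives the number of components of the period $n$ locus in every finite cover of parameter space. It is a dynamical counterpart of the toric Bertini theorem.
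\end{abstract}

\section{Introduction}
Curves defined by a critical orbit relation organise the parameter space of cubic polynomials. Their study goes back to Branner and Hubbard \cite{BH}, and to Milnor \cite{Mil}, who asked whether they are irreducible. This article is about a stronger property: whether they stay irreducible when the polynomials carry any additional algebraic structure.

Fix $d\geq3$. Let $\PP=\C^{d-1}$, with coordinates $(c_1,\dots,c_{d-2},v)$, be the space of polynomials
\begin{equation}\label{form}
f(x)=v+d\int_0^x y\,(y-c_1)\cdots(y-c_{d-2})\,dy .
\end{equation}
The critical points are $0,c_1,\dots,c_{d-2}$, and we mark $0$. The space $\PP$ is a finite cover of the moduli space of degree $d$ polynomials. For $d=3$, a translation identifies \eqref{form} with the normal form $z^3-3a^2z+2a^3+b$, where $c_1=-2a$ and $v=b-a$.

Let $\mathscr S_{k,n}$ be the locus where $0$ has exact preperiod $k$ and exact period $n$, and write $\Sn=\mathscr S_{0,n}$. Milnor's question has grown into the following conjecture.

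\begin{conjecture}
For $d=3$, the image of each $\mathscr S_{k,n}$ in moduli space is irreducible.
\end{conjecture}

Buff, Epstein and Koch \cite{BEK} proved it for $n=1$, Patra \cite{Pat} for $n=2$, and Arfeux and Kiwi \cite{AK} for $k=0$. The case $n=1$ in prime degree is studied in \cite{Pat2}. Arfeux and Kiwi then asked whether $\Sn$ stays irreducible after one marks a second periodic point. One can ask the same question for an arbitrary finite cover of $\PP$.

There is a model for the answer. The toric Bertini theorems of Zannier \cite{Zan} and Fuchs, Mantova and Zannier \cite{FMZ} say that a cover of a torus stays irreducible over most subtori, provided that it stays irreducible after pullback by isogenies. In our setting, the following covers play the role of isogenies. For $K\geq0$, let $Y_K$ be the normalization of
$$\{(f,u)\in\PP\times\C : f^K(u)=0\}.$$
Thus $Y_0=\PP$. Each $Y_K$ has a section over $\Sn$, for $n>K$, namely
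$$\sigma_n(f)=\bigl(f,\,f^{n-K}(0)\bigr).$$
We prove that these covers are the only obstruction.

Let $B\subset\PP$ be a hypersurface. Define $K(B)$ to be the largest $k$ such that some relation $f^k(c_i)=0$ holds identically on a component of $B$ on which $0$ is not identically periodic. Put $K(B)=0$ if there is no such relation. This number is finite, since an orbit meets a non-periodic point at most once. For a variety $V$ over $\PP$, we write $V\setminus B$ for the complement of the preimage of $B$.

\begin{theorem}\label{main}
Let $d\geq3$, let $B\subset\PP$ be a hypersurface, and let $K\geq K(B)$. The variety $Y_K$ is irreducible. For all large $n$, the variety $\Sn$ is irreducible and $\sigma_n$ induces a surjection
$$\pi_1(\Sn\setminus B)\longrightarrow\pi_1(Y_K\setminus B).$$
In particular, if $K(B)=0$, then $\pi_1(\Sn\setminus B)\to\pi_1(\PP\setminus B)$ is surjective for all large $n$.
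\end{theorem}

\begin{theorem}\label{bertini}
Let $\psi:W\to\PP$ be finite and surjective, with $W$ normal and irreducible. Let $B$ be its branch divisor, and let $K\geq K(B)$. For all large $n$, the varieties $\psi^{-1}(\Sn)$ and $W\times_{\PP}Y_K$ have the same number of irreducible components. In particular, if $K(B)=0$, then $\psi^{-1}(\Sn)$ is irreducible for all large $n$.
\end{theorem}

We know of no earlier result on the restriction of arbitrary covers to these loci, even for $d=3$. As one application, we answer the question of Arfeux and Kiwi for large $n$, in every degree.

\begin{corollary}\label{dyn}
Fix $\ell\geq1$. For all large $n$, the polynomial $f^\ell(z)-z$ has the same Galois group over $\C(\Sn)$ as over $\C(\PP)$. The variety of pairs $(f,z)$, with $f\in\Sn$ and $z$ of exact period $\ell$, is irreducible.
\end{corollary}

The proof uses Nori's Lefschetz theorem \cite{Nor}, which applies to smooth curves of positive self-intersection. After cutting by a plane, $\Sn$ becomes a curve that is very singular at infinity. The main point is that its self-intersection is still at least a constant times $d^n$ after these singularities are resolved. We obtain this by comparing two discriminants over the field of Puiseux series. The use of that field in this subject is due to Kiwi \cite{Kiw}. Making the curve transverse to $B$ then costs only $o(d^n)$, by a theorem of Yamanoi \cite{Yam}.

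The article is organised as follows. Section \ref{prelim} reduces the problem to a plane, and Section \ref{notations} fixes notation. Section \ref{tools} collects the tools and describes the dynamics over Puiseux series. Section \ref{irr} proves irreducibility for large $n$, which for $d=3$ is contained in \cite{AK}. Section \ref{pos} proves the positivity estimate. Section \ref{proof} proves Theorem \ref{main}, and Section \ref{appl} deduces the other results. Section \ref{limits} states what the method leaves open.

\section{Preliminaries}\label{prelim}
Put $x_j=f^j(0)$. It is monic in $v$, of degree $d^{j-1}$. We use the following case of transversality. See \cite[Theorem 5.2]{Mil} for $d=3$, and \cite{LSS} in general, applied to the polynomials with the same critical multiplicities as the given one.

\begin{lemma}\label{smooth}
The differential of $x_n$ does not vanish at any point of $\{x_n=0\}$. Hence $\{x_n=0\}$ is the disjoint union of the smooth closed hypersurfaces $\mathscr S_k$, $k\mid n$.
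\end{lemma}

Fix $B$ and $K\geq K(B)$. Choose a hypersurface $B'\supset B$ outside which $\{f^K(u)=0\}$ is \'etale over $\PP$. Consider the planes
$$\Pi=\{c_i=\alpha_it+\beta_i,\ 1\leq i\leq d-2\}\subset\PP,$$
with coordinates $(t,v)$. Put $g(x)=d\int_0^xy\prod_i(y-\alpha_i)\,dy$.

\begin{lemma}\label{plane}
For very general $(\alpha,\beta)$ the following hold.
\begin{enumerate}
\item $g(x)=x^2\prod_{j=1}^{d-2}(x-\gamma_j)$, with the $\gamma_j$ distinct and non-zero.
\item Every curve $\{x_n=0\}\cap\Pi$ is smooth and reduced.
\item If $0$ is not identically periodic on a component of $B\cap\Pi$, then no relation $f^k(c_i)=0$ with $k>K$ holds identically on it.
\item The map $\pi_1(\Pi\setminus B')\to\pi_1(\PP\setminus B')$ is surjective.
\end{enumerate}
\end{lemma}
\begin{proof}
Condition (1) is open and non-empty. The affine group of $\C^{d-2}$ is transitive, so Kleiman's theorem applies. It gives (2). It also shows that $\Pi$ meets countably many given subvarieties of codimension two in finite sets, which gives (3).

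Over a Zariski open set $U\subset\C^{d-2}$, the projection $\PP\setminus B'\to\C^{d-2}$ is a fibration with connected fibres. By Zariski's theorem, a general line section of $U$ carries all of $\pi_1(U)$. This gives (4).
\end{proof}

We fix such a plane, and put $H_n=\Sn\cap\Pi$ and $Y_\Pi=\{f^K(u)=0\}\subset\Pi\times\C$.

Let $n$ be large, and put $m=n-K$ and $w=x_m-u$. In the coordinates $(t,v,w)$, the surface $Y_\Pi$ has the equation
\begin{equation}\label{Fw}
F_w(v):=f^K(x_m-w)=0 .
\end{equation}
This polynomial is monic in $v$ of degree $d^{n-1}$, and $F_0=x_n$. So $Y_\Pi$ is smooth along $\{w=0\}$, and $\{w=0\}$ is a reduced copy of $\{x_n=0\}\cap\Pi$. We identify $H_n$ with its copy. The same computation over $\PP$ shows that $\sigma_n$ lands in the smooth locus of $\{f^K(u)=0\}$, so it is well defined.

\section{Notations}\label{notations}
\begin{itemize}
\item $N=d^{n-1}$ and $F=F_0$. The derivatives $F'$ and $F_w'$ are taken in $v$, while $f'$ is taken in $x$.
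\item The symbols $O(\cdot)$ and $o(\cdot)$ refer to $n\to\infty$, with $d,B,K,\Pi$ fixed.
\item $\LL$ is the completed field of Puiseux series in $1/t$. We put $|t|=\tau>1$, and $\log$ has base $\tau$.
\item $D(x,r)$ is the closed disc in $\LL$, and $x\approx y$ means $|x-y|<|y|$.
\item A \emph{root} is a zero in $\LL$ of a polynomial in $v$.
\item $\mathcal A=\{0,\gamma_1,\dots,\gamma_{d-2}\}$. A point $x\in\LL$ \emph{has the letter} $\gamma\in\mathcal A$ if $|x-\gamma t|<\tau$.
\item For a word $\kappa$ in the alphabet $\mathcal A$, $z(\kappa)$ is its number of zeros. We call $\kappa=\kappa_1\cdots\kappa_{n-1}$ \emph{periodic} if $\kappa_1\cdots\kappa_{n-1}0$ is a power of a shorter word.
\item For $v\in\LL$, $\delta_k=|(f^k)'(v)|=\prod_{j=1}^k|f'(x_j)|$, and $\delta_0=1$.
\end{itemize}

\section{Basic lemmas and tools}\label{tools}
\subsection{The theorems of Nori and Yamanoi}
The first statement is the weak Lefschetz theorem of \cite{Nor}, applied to a tubular neighbourhood of an embedded curve.

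\begin{theorem}\label{nori}
Let $X$ be a smooth projective surface, and let $H\subset X$ be a smooth irreducible curve with $H^2>0$. Let $E\subset X$ be a curve that meets $H$ transversally, at smooth points of $E$. Then $\pi_1(H\setminus E)\to\pi_1(X\setminus E)$ is surjective.
\end{theorem}

The second is a case of \cite[Theorem 2]{Yam}.

\begin{theorem}\label{yam}
Let $a_1,\dots,a_q$ be distinct rational functions on a smooth projective curve $C$, with $q\geq3$. For every other rational function $x$ on $C$,
$$(q-3)\deg x\leq\sum_{i}\#\{P\in C: x(P)=a_i(P)\}+O(1),$$
where the constant does not depend on $x$.
\end{theorem}

\subsection{Covers of discs}
\begin{lemma}\label{RH}
Let $\Omega$ be a connected component of the preimage of an open disc under a finite morphism from a smooth projective curve over $\LL$ to $\mathbb P^1$. If $\Omega$ has degree $\mu$ over the disc, then it contains at least $\mu-1$ ramification points, counted with multiplicity.
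\end{lemma}
\begin{proof}
The residue characteristic is zero. So over a thin annulus at the boundary, the cover is a union of $r\geq1$ Kummer covers \cite[\S6.3]{Ber}. Gluing in $r$ discs gives a connected cover of $\mathbb P^1$, of some genus $p\geq0$. By the Riemann--Hurwitz formula, $\Omega$ contains $\mu+r-2+2p$ ramification points.
\end{proof}

\subsection{Dynamics over Puiseux series}
Let $v\in\LL$. If $|v|>\tau$, then $|x_{j+1}|=|x_j|^d$ for all $j\geq1$. If $|v|\leq\tau$, then $f(tX)/t^d$ reduces to $g(X)$, and Lemma \ref{plane}(1) gives the following facts.
\begin{itemize}
\item If $|x|>\tau$, then $|f(x)|=|x|^d$. On $D(0,\tau)$ the map $f$ is $\tau^{d-1}$-Lipschitz.
\item If $|f(x)|<\tau^d$, then $x$ has a letter.
\item If $0<|x|<\tau$, then $f(x)-v\approx ax^2$ and $f'(x)\approx2ax$, where $a=f''(0)/2$ and $|a|=\tau^{d-2}$.
\item If $x$ has a letter, then
\begin{equation}\label{der}
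|f'(x)|=\tau^{d-2}|x|,\qquad f(D(x,r))=D\bigl(f(x),|f'(x)|\,r\bigr)\quad(0<r\leq|x|).
\end{equation}
If $r<|x|$, then $f$ is injective on $D(x,r)$, and $f'\approx f'(x)$ there.
\end{itemize}
In particular, if $k\geq2$ and $|x_k|<\tau^d$, then $x_1,\dots,x_{k-1}$ have letters.

To a root $v$ of $F_w$ we attach the points
$$y_j=x_j\quad(j<m),\qquad y_j=f^{j-m}(x_m-w)\quad(m\leq j\leq n).$$
Thus $y_1=v$ and $y_n=0$. The chain rule gives
\begin{equation}\label{chain}
F_w'(v)=\sum_{k=0}^{n-1}\ \prod_{j=k+1}^{n-1}f'(y_j).
\end{equation}

\begin{lemma}\label{count}
Let $|w|<\tau^d$. At each root of $F_w$, the points $y_1,\dots,y_{n-1}$ have letters. Each word $\kappa$ of length $n-1$ arises from exactly $2^{z(\kappa)}$ roots, counted with multiplicity.
\end{lemma}
\begin{proof}
Write the $n-1$ equations relating $y_j$ to $y_{j+1}$ in the variables $X_j=y_j/t$, and divide them by $t^d$. The $j$-th equation has integral coefficients and top degree term $X_j^d$, and it reduces to $g(X_j)=0$. So the equations define a free algebra of rank $N$ over the valuation ring. Hensel's lemma decomposes it according to the solutions of the reduced system, with their multiplicities.
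\end{proof}

\begin{lemma}\label{return}
Let $k\geq2$ and $|x_k|<\tau^d$. Suppose that $\delta_j\geq1$ for $j<k$, and put $r_0=\min_{1\leq j<k}|x_j|/\delta_{j-1}$. Then there is $1\leq i<k$ with
$$|x_k-x_i|\leq\delta_{k-1}r_0\qquad\text{and}\qquad\delta_{i-1}\leq\delta_{k-1}.$$
\end{lemma}
\begin{proof}
Let $V=D(v,r_0)$. By \eqref{der}, $f^l(V)=D(x_{l+1},\delta_lr_0)$ for $l<k$. Let $j$ attain the minimum. Then $0\in f^{j-1}(V)$, so $v\in f^j(V)$. As $\delta_j\geq1$, we get $f^j(V)\supset V$. Hence $f^{k-1}(V)\supset f^{k-1-j}(V)$, and $i=k-j$ works.
\end{proof}

\begin{lemma}\label{renorm}
\begin{enumerate}
\item Suppose that $x_1,\dots,x_k$ have letters, that $\delta_j>1$ for $0<j<k$, and that $\delta_k\leq1$. Put $\xi=a\,(f^{k-1})'(v)\,x$ and $U=\{|\xi|\leq1\}$. Then $f^k(U)=U$, and $f^k$ reduces on $U$ to a map $\xi^2+\gamma$. For $0<j<k$, every $x\in f^j(U)$ satisfies $x\approx x_j$.
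\item If $\tau<|x_m|<\tau^d$, then $1\leq\delta_j\leq\delta_{m-1}$ for all $j<m$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The disc $U$ has radius $s=\tau^{2-d}/\delta_{k-1}$, and $|x_k|\leq s$ because $\delta_k\leq1$. We have $f(U)=D(v,r)$ with $r=s/\delta_{k-1}$. For $k=1$ the claim follows.

Let $k\geq2$, and suppose that $r_0\leq r$. Lemma \ref{return} gives $i<k$ with $|x_i|\leq s$ and $\delta_{i-1}\leq\delta_{k-1}$. Then $\delta_i=\delta_{i-1}\tau^{d-2}|x_i|\leq1$, a contradiction. So $r<r_0$. By \eqref{der}, $f^{k-1}$ is injective on $f(U)$, with derivative $\approx(f^{k-1})'(v)$. All the assertions follow.

(2) If some $\delta_k\leq1$ with $0<k<m$, then (1) applies to the least such $k$, and the critical orbit stays in $D(0,\tau)$. So $\delta_j\geq1$ for $j<m$. Lemma \ref{return} with $k=m$ now gives $\delta_{m-1}r_0\geq|x_m|>\tau$. On the other hand, $\delta_{j-1}r_0\leq|x_j|\leq\tau$ for $j<m$.
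\end{proof}

\subsection{The discriminant}
At a root $e$ of $H_n$ we have $F'(e)=(f^{n-1})'(e)\,T(e)$, where
$$T(e)=\sum_{j=0}^{n-1}\frac1{(f^j)'(e)}$$
is the usual transversality sum. For $d=3$, formula \eqref{disc} below corresponds to the Euler characteristic formula of Bonifant, Kiwi and Milnor \cite{BKM}.

\begin{lemma}\label{unit}
We have $|T(e)|=1$, and $T(e)\approx1$ if the word of $e$ is not periodic. If $A$ is a union of components of $H_n$, of degree $\deg A$ in $v$, then
\begin{equation}\label{disc}
\sum_{e\in A}\log|F'(e)|=(d-2)(n-1)\deg A .
\end{equation}
\end{lemma}
\begin{proof}
Let $k\geq1$ be least with $\delta_k\leq1$. Then $k\leq n$, since $\delta_n=0$. If $k=n$, then $T(e)\approx1$.

Let $k<n$. By Lemma \ref{renorm}(1), $n=qk$ for some $q$, and the word of $e$ is periodic. Let $\xi_l$ be the reduction of the $\xi$-coordinate of $x_{lk}$. Suppose that $\xi_l=0$ for some $0<l<q$. Then $f^{lk}$ maps $\{|\xi|<1\}$ into itself and strictly decreases distances. This is impossible, because that disc contains the distinct periodic points $0$ and $x_{lk}$.

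It follows that $\delta_{ik+j}=\delta_j$ for $0\leq j<k$ and $i<q$, and that $(f^{ik})'(e)$ reduces to $\prod_{l=1}^i2\xi_l$. Hence $T(e)\prod_{l=1}^{q-1}2\xi_l$ reduces to
$$\sum_{i=0}^{q-1}\ \prod_{l=i+1}^{q-1}2\xi_l .$$
Since $\xi_q=0$, the parameter $\gamma$ and all the $\xi_l$ are algebraic integers. The sum is $1$ modulo $2$, so it is non-zero; this is Gleason's argument. Thus $|T(e)|=1$.

By \eqref{der}, $\log|F'(e)|=(d-2)(n-1)+\sum_{j=1}^{n-1}\log|x_j(e)|$. Each of these $x_j$ is a unit on $A$, so its norm to $\C[t]$ is a non-zero constant. Summing over $e\in A$ gives \eqref{disc}.
\end{proof}

\section{Irreducibility of $\Sn$ and $Y_K$}\label{irr}
\begin{lemma}\label{trace}
Let $n\geq2$. One component of $H_n$ contains all the roots of $F$ whose word is not periodic.
\end{lemma}
\begin{proof}
These roots lie on $H_n$, since a root of smaller period has a periodic word. Let $A$ be a component of $H_n$. For $\varphi\in\C[t,v]$, the form $\varphi\,dt/F'$ is holomorphic on $A$ by Lemma \ref{plane}(2). Taking its trace to the $t$-line, we see that
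$$\Lambda_A(\varphi)=\sum_{e\in A}\frac{\varphi(e)}{F'(e)}$$
is a polynomial in $t$. For $\gamma\in\mathcal A$ and a word $\kappa$, put
$$p_\gamma(x)=x\prod_{\gamma'\in\mathcal A\setminus\{\gamma\}}(x-\gamma't),\qquad\varphi_\kappa=\prod_{j=1}^{n-1}p_{\kappa_j}(x_j).$$
If $x\neq0$ has a letter, then $|p_\gamma(x)/f'(x)|\leq1$. The reduction of this quotient is $0$ unless the letter is $\gamma$. In that case it is $1$ for $\gamma\neq0$, and $1/2$ for $\gamma=0$.

By Lemma \ref{unit}, $|\Lambda_A(\varphi_\kappa)|\leq1$, so $\Lambda_A(\varphi_\kappa)$ is a constant. If $\kappa$ is not periodic, this constant is
$$2^{-z(\kappa)}\cdot\#\{e\in A\text{ with word }\kappa\}.$$
All the $\varphi_\kappa$ are congruent modulo $t$. So the difference of two of these constants is divisible by $t$, and hence is zero.

By Lemma \ref{count}, exactly one root has the non-periodic word $\gamma_1\cdots\gamma_1$. If $A$ contains it, the common constant is $1$. By Lemma \ref{count} again, $A$ then contains every root with a non-periodic word.
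\end{proof}

\begin{lemma}\label{large}
There is $c>0$ such that every component $A$ of every $H_n$ satisfies $\deg A\geq c\,d^{3n/4}$.
\end{lemma}
\begin{proof}
We estimate a Vandermonde determinant. View $A$ as a monic polynomial in $v$, of degree $b$. The cofactor $F/A$ is a unit on $A$, so \eqref{disc} gives $\log|\Disc A|=(d-2)(n-1)b$.

Put $\psi_\epsilon(x)=x^\epsilon$ for $0\leq\epsilon\leq d-2$, and $\psi_{d-1}(x)=(f(x)-v)/x$. At a root we have $\log|\psi_\epsilon(x_j)|\leq\epsilon$. We also have $\log|\psi_{d-1}(x_j)|\leq(d-1)/2$. Indeed, this logarithm is at most $0$ for a non-zero letter. For the letter $0$ it equals $d-2+\log|x_j|$, and $\tau^{d-2}|x_j|^2\leq\tau$. The mean of these $d$ bounds is $(d-1)^2/2d$.

For $i=\sum_j\epsilon_jd^{j-1}<b$ written in base $d$, the product $\prod_j\psi_{\epsilon_j}(x_j)$ is monic in $v$ of degree $i$. So $\Disc A$ is, up to sign, the square of the determinant of the values of these products at the roots of $A$. Each digit occurs in position $j$ for at most $b/d+d^{j-1}$ values of $i$. Therefore
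$$(d-2)(n-1)b\leq b\Bigl(\frac{(d-1)^2}{d}\log_db+O(1)\Bigr).$$
Since $d(d-2)/(d-1)^2\geq3/4$, the lemma follows.
\end{proof}

\begin{proposition}\label{irrprop}
For all large $n$, both $H_n$ and $\Sn$ are irreducible. The varieties $Y_\Pi$ and $Y_K$ are irreducible.
\end{proposition}
\begin{proof}
By Lemma \ref{count}, the number of roots with a periodic word is at most
$$\sum_{p\mid n,\ p\text{ prime}}(2^p+d-2)^{n/p}\leq n\,(d+2)^{n/2}.$$
As $(d+2)^2<d^3$, this is $o(d^{3n/4})$. Lemmas \ref{trace} and \ref{large} show that $H_n$ is irreducible for large $n$. The components of $\Sn$ are disjoint and surject onto $\C^{d-2}$, so each meets $\Pi$. Hence $\Sn$ is irreducible.

Now let $n$ be a large prime. Then $\{w=0\}=H_n\sqcup\{v=0\}$. By \eqref{Fw}, each component of $Y_\Pi$ is finite over the $(t,w)$-plane. Its degree is at least $d^{m-1}>1$, because $x_m$ has a larger pole than $u$ at $v=\infty$. So each component contains $H_n$. Since $Y_\Pi$ is smooth along $H_n$, there is only one component. Finally, $Y_\Pi\setminus B'$ is the restriction to $\Pi$ of the \'etale cover $Y_K\setminus B'$, so $Y_K$ is irreducible too.
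\end{proof}

\section{Positivity at infinity}\label{pos}
Let $\mathcal Y$ be the smooth projective model over $\LL$ of the curve $F_w(v)=0$. The function $w$ has degree $N$ on $\mathcal Y$. Its zeros are simple, and they correspond to the roots $e$ of $F$.

Let $\rho_e$ be the largest $R\leq\tau^d$ such that the component of $\{|w|<R\}$ containing $e$ has no ramification point of $w$. Let $U_e$ be that component for $R=\rho_e$, and put $\lambda_e=\log\rho_e\in\mathbb Q$. By Lemma \ref{RH}, $w$ maps $U_e$ isomorphically onto an open disc. Two such components are nested or disjoint, and each contains one zero of $w$. So the $U_e$ are pairwise disjoint.

\begin{theorem}\label{positive}
For all large $n$, we have $\sum_{e\in H_n}\lambda_e\geq N/4$.
\end{theorem}

We first bound the ramification of $w$. Put $\Delta(w)=\Disc_vF_w$. Let $\nu(R)$ be the number of zeros $\zeta$ of $\Delta$ with $|\zeta|<R$, counted with multiplicity. It bounds the number of ramification points in $\{|w|<R\}$. Put
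$$J(R)=\sum_{\Delta(\zeta)=0}\log^+\frac R{|\zeta|}=\int_0^R\nu(r)\,d\log r .$$

\begin{lemma}\label{jensen}
We have $J(\tau^d)\leq\dfrac{d}{d-1}N+o(N)$.
\end{lemma}
\begin{proof}
Let $\tau<R<\tau^d$ with $\log R$ rational. Choose $w$ with $|w|=R$ and $|w-\zeta|=\max(R,|\zeta|)$ for all zeros $\zeta$ of $\Delta$. Then
$$J(R)=\log|\Delta(w)|-\log|\Delta(0)|.$$
All the error terms below are uniform in $R$.

\emph{The value at $0$.} At a root of exact period $k\mid n$, we have $F'=\partial x_k/\partial v$, because $f'(0)=0$. Applying \eqref{disc} to each $H_k$ gives
\begin{equation}\label{at0}
\log|\Delta(0)|=(d-2)(n-1)N+O(n\,d^{n/2}).
\end{equation}

\emph{The derivative at a root of $F_w$.} At such a root $|y_m|\leq\tau$, so $|x_m|=R$ and Lemma \ref{renorm}(2) applies. Put $\tilde\delta_k=\prod_{j=1}^k|f'(y_j)|$. For $k<m$ we have $\tilde\delta_k=\delta_k\geq1$.

Let $m\leq j<n$. Since $f^{n-j}(y_j)=0$, the Lipschitz bound gives $|x_{n-j}|\leq\tau^{(d-1)K}|y_j|$. Since $\delta_{n-j}\geq1$, we have $|f'(x_{n-j})|\geq\tau^{-(d-1)K}$. So $|f'(y_j)|\geq\tau^{-2(d-1)K}$ by \eqref{der}. With $l=2K^2$, we obtain $\tilde\delta_k\geq\delta_{m-1}\tau^{-(d-1)l}$ for $m\leq k<n$. By \eqref{chain},
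$$|F_w'|\leq\tilde\delta_{n-1}\cdot\max\bigl(1,\ \tau^{(d-1)l}/\delta_{m-1}\bigr).$$

The last factor is at most $\tau^{(d-1)l}$. It equals $1$ if $l$ consecutive points among $x_1,\dots,x_{m-1}$ have non-zero letters, by \eqref{der} and Lemma \ref{renorm}(2). By Lemma \ref{count}, the letters of a random root are independent, and each is non-zero with probability $(d-2)/d$. So all but $o(N)$ roots have such a run. Summing over the roots and using \eqref{der},
\begin{equation}\label{atw}
\log|\Delta(w)|\leq(d-2)(n-1)N+\sum_{j=1}^{n-1}\ \sum_{F_w=0}\log|y_j|+o(N).
\end{equation}

\emph{The resultants.} All the polynomials involved are monic in $v$. At a root of $x_j$, the critical orbit stays in $D(0,\tau)$, so $|f^i(x_m-w)|=R^{d^i}$ for $i\geq0$. For $j<m$ this gives
$$\sum_{F_w=0}\log|y_j|=\sum_{x_j=0}\log|F_w|=d^{j-1+K}\log R .$$
For $m\leq j<n$, we have $F_w\equiv x_{n-j}$ modulo the polynomial $y_j=f^{j-m}(x_m-w)$. Hence
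$$\sum_{F_w=0}\log|y_j|=\sum_{y_j=0}\log|x_{n-j}|=\sum_{x_{n-j}=0}\log|y_j|=d^{K-1}\log R .$$
So the double sum in \eqref{atw} is $N\log R/(d-1)+O(1)$. Subtract \eqref{at0} and let $R\to\tau^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{positive}]
Let $b(R)$ be the number of roots $e$ of $F$ with $\rho_e<R$, so that
$$\sum_e(d-\lambda_e)=\int_0^{\tau^d}b(R)\,d\log R .$$
Apart from finitely many $R$, the number $b(R)$ is the sum of the degrees $\mu(\Omega)$ of the components $\Omega$ of $\{|w|<R\}$ with $\mu(\Omega)\geq2$. By Lemma \ref{RH},
\begin{equation}\label{slack}
b(R)\leq2\nu(R)-\sum_{\mu(\Omega)\geq2}\bigl(\mu(\Omega)-2\bigr).
\end{equation}
If $d\geq4$, we drop the last sum. Lemma \ref{jensen} then gives
$$\sum_e\lambda_e\geq\frac{d(d-3)}{d-1}N-o(N)\geq\frac43N-o(N).$$

For $d=3$ the main term vanishes, and we need the last sum in \eqref{slack}. Let $\tau<R<\tau^3$. Let $e$ be a root at which $x_1$, $x_{m-2}$ and $x_{m-1}$ have the letter $0$. We claim that the component $\Omega$ containing $e$ has $\mu(\Omega)\geq4$.

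We have $|u|\leq\tau$ wherever $|v|\leq\tau$. So $\Omega$ is finite over a component $\Omega_0$ of $\{|x_m|<R\}$ in the $v$-line, and $|w|=|x_m|$ near its boundary. Hence $\mu(\Omega)$ is a positive multiple of the number of zeros of $x_m$ in the disc $\Omega_0$.

The letters of $x_1,\dots,x_{m-1}$ are constant on $\Omega_0$. Since $\tau|v|^2=|x_2-v|\leq\tau$, we have $|v|\leq1$ there. Near the boundary of $\Omega_0$ we have $|x_m|>\tau$. There $|x_m|=\tau|x_{m-1}|^2$, so $|x_{m-1}|>1$, and so $|x_{m-1}|=\tau|x_{m-2}|^2$. Thus $x_m$ has four times as many zeros in $\Omega_0$ as $x_{m-2}$. This proves the claim.

By Lemma \ref{count}, there are $8N/27$ such roots. As $\mu-2\geq\mu/2$ for $\mu\geq4$, the last sum in \eqref{slack} is at least $4N/27$ for $1<\log R<3$. Therefore $\sum_e\lambda_e\geq8N/27-o(N)$.

In both cases, the $O(d^{n/2})$ roots of period less than $n$ contribute at most $d$ each. Removing them proves the theorem.
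\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}
Let $Z\subset Y_\Pi$ be the reduced preimage of $B$. This curve does not depend on $n$. The next lemma shows that $H_n$ has few tangencies with it. Gratton, Nguyen and Tucker \cite{GNT} apply Yamanoi's theorem to iterated preimages in a similar way.

\begin{lemma}\label{excess}
Let $C$ be the smooth projective model of a component of $Z$. As $n\to\infty$ through the values for which $w=x_m-u$ is not identically zero on $C$,
$$\sum_{P\in C}(\ord_Pw-1)^+=o(N).$$
\end{lemma}
\begin{proof}
If $0$ is identically preperiodic on $C$, then only finitely many functions $w$ occur, and we are done. Assume that it is not, and fix $i\geq1$.

The function $u$ is not a critical value of $f^i$ over $\C(C)$. Indeed, $u=f^j(0)$ would make $0$ periodic. A relation $u=f^j(c_l)$ with $j\geq1$ would give $f^{j+K}(c_l)=0$, against Lemma \ref{plane}(3). So $u$ has $q=d^i$ distinct preimages $a_1,\dots,a_q$ under $f^i$. They are defined on a finite cover of $C$.

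Apply Theorem \ref{yam} on this cover to $x=x_{m-i}$. Outside a finite set independent of $n$, each point with $x=a_j$ lies over a zero of $w$ and is counted for only one $j$. On $C$ we have $\deg w=q\deg x+O(1)$. Dividing by the degree of the cover, we get
$$\#\{P\in C:w(P)=0\}\geq(1-3/q)\deg w-O(1).$$
So the sum in the lemma is at most $(3/q)\deg w+O(1)$. Now $\deg w=O(N)$, with a constant independent of $q$, and $q$ is arbitrarily large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The irreducibility assertions are Proposition \ref{irrprop}. Let $n$ be large, so that $H_n$ is irreducible and is not contained in $B'$.

\emph{Step 1: a base change.} Choose $\eta\geq2$ such that every root $e$ of $H_n$ lies in $\C((t^{-1/\eta}))$ and has $a_e:=\eta\lambda_e\in\Z$. Put $t=h(s)$, where $h$ is a general polynomial of degree $\eta$. Its monodromy group is the symmetric group, and its finite critical values avoid any finite set given in advance. Let $Y'$, $H'$ and $Z'$ be the pullbacks of $Y_\Pi$, $H_n$ and $Z$.

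A cover of the line that is branched only at infinity is trivial. So the Galois closure of $h$ is linearly disjoint over $\C(t)$ from the function fields of $H_n$ and $Y_\Pi$. Hence $H'$ is smooth and irreducible, and $Y'\setminus B'\to Y_\Pi\setminus B'$ is a connected ramified cover with primitive monodromy. This cover factors through no non-trivial \'etale cover. Therefore
\begin{equation}\label{bc}
\pi_1(Y'\setminus B')\longrightarrow\pi_1(Y_\Pi\setminus B')\quad\text{is surjective.}
\end{equation}

\emph{Step 2: a compactification.} Put $\varsigma=1/s$. For a root $e$ of $H_n$, put $w_e=\varsigma^{a_e}w$. Let $X_e$ be the normalization of $\mathbb P^1_s\times\mathbb P^1_{w_e}$ in the function field of $Y'$. The branch $e$ of $H'$ passes through a point $Q_e\in X_e$ over $\varsigma=w_e=0$.

On $U_e$, the function $v$ is a power series in $w_e$ with coefficients in $\C((\varsigma))$. It converges for $|w_e|<1$, and is bounded by $\tau$ by Lemma \ref{count}. Thus $\varsigma^\eta v\in\C[[\varsigma,w_e]]$. So the finite normal cover $X_e$ has a formal section through $Q_e$, and is \'etale there. Hence $Q_e$ is a smooth point with local coordinates $(\varsigma,w_e)$. The points of $\mathcal Y$ that specialize to $Q_e$ are those of $U_e$.

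Take a smooth projective model that, near $s=\infty$, dominates all the $X_e$. Over finite $s$, let it be a resolution of the projective closure of $Y'$ that is an isomorphism over the smooth locus of $Y'$. The fibres of this model over the points $Q_e$ are pairwise disjoint, because the $U_e$ are. Each fibre is obtained by blowing up a smooth point, so we may contract all of them. Call the resulting smooth projective surface $X$.

The closure $\bar H$ of $H'$ in $X$ is smooth. It meets $\{s=\infty\}$ exactly at the points $Q_e$, and near $Q_e$ it has the equation $w_e=0$. In a neighbourhood of $\bar H$, the divisor of $w$ is $\bar H$ minus $a_e$ times the curve $\{\varsigma=0\}$ near each $Q_e$. By Theorem \ref{positive},
\begin{equation}\label{selfint}
\bar H^2=\sum_ea_e\geq\eta N/4 .
\end{equation}

\emph{Step 3: transversality.} Let $E\subset X$ be the union of $\{s=\infty\}$, the polar curve of $v$, and the preimage of $B$. Near $\bar H$, it consists of the curves $\{\varsigma=0\}$ and the closure of $Z'$. Components of $Z$ on which $w$ vanishes identically have period less than $n$, and do not meet $\bar H$. Let $\epsilon_n=o(N)$ be the total of the sums in Lemma \ref{excess} over the other components.

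At a finite point where $Z'$ meets $\bar H$ with multiplicity $\mu\geq2$, at most $\mu$ blow-ups make $E$ transverse to $\bar H$. The curve $Z$ has boundedly many singular points, so these multiplicities add up to at most $\eta(2\epsilon_n+O(1))$.

At $Q_e$, the number of blow-ups needed is at most the intersection multiplicity of $\bar H$ with the closure of $Z'$. A branch $\beta$ through $Q_e$ contributes
$$\ord_\beta w_e\leq\ord_\beta w+\eta d\,\ord_\beta\varsigma,$$
since $\lambda_e\leq d$. The sum of $\ord_\beta\varsigma$ over all branches is at most the degree of $Z$ over the $t$-line. So these contributions add up to at most $\eta(\epsilon_n+O(1))$.

Each blow-up lowers $\bar H^2$ by one and does not change $X\setminus E$. By \eqref{selfint}, the final self-intersection is at least
$$\eta\bigl(N/4-3\epsilon_n-O(1)\bigr),$$
where the constants do not depend on $\eta$. This is positive for large $n$.

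\emph{Step 4: conclusion.} By Theorem \ref{nori}, $\pi_1(\bar H\setminus E)\to\pi_1(X\setminus E)$ is surjective. The smooth surface $X\setminus E$ maps to $Y_K\setminus B$, and it contains $Y'\setminus B'$. Consider the maps
$$\pi_1(Y'\setminus B')\to\pi_1(Y_\Pi\setminus B')\to\pi_1(Y_K\setminus B')\to\pi_1(Y_K\setminus B).$$
The first is surjective by \eqref{bc}. The second is surjective by Lemma \ref{plane}(4), since $Y_K\setminus B'$ is a connected \'etale cover. The third is surjective because $Y_K$ is normal.

Hence $\pi_1(\bar H\setminus E)\to\pi_1(Y_K\setminus B)$ is surjective. This map factors through $\sigma_n:\Sn\setminus B\to Y_K\setminus B$, which proves the theorem.
\end{proof}

\section{Covers and monodromy}\label{appl}
\begin{proof}[Proof of Theorem \ref{bertini}]
The branch locus of $\psi$ is a hypersurface or is empty, by purity. A finite surjection from an irreducible variety onto a normal one is universally open. So the components of $\psi^{-1}(\Sn)$ dominate $\Sn$, and those of $W\times_{\PP}Y_K$ dominate $Y_K$.

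For large $n$, these two sets of components correspond to the orbits of $\pi_1(\Sn\setminus B)$ and of $\pi_1(Y_K\setminus B)$ on a fibre of $\psi$. By Theorem \ref{main}, the two groups have the same image in $\pi_1(\PP\setminus B)$.
\end{proof}

The hypothesis $K(B)=0$ in the last assertion cannot be removed. The irreducible cover $W=Y_1$ has degree $d$, and has a section over every $\Sn$.

Theorem \ref{main} concerns the full topological fundamental group. So one bound on $n$ serves for all covers and local systems on $\PP\setminus B$ at once. For example, if $K(B)=0$ and $n$ is large, then every local system on $\PP\setminus B$ has the same monodromy group on $\Sn\setminus B$.

\begin{proof}[Proof of Corollary \ref{dyn}]
Let $B$ be the zero set of the discriminant of $f^\ell(z)-z$. Every polynomial in $B$ has a parabolic cycle.

For $k\geq1$, the function $f^k(c_i)$ is monic in $v$. So each component of its zero set contains a point with $c_1=\dots=c_{d-2}=0$. This point is a polynomial $x^d+v$ with a periodic critical point, which has no parabolic cycle. Hence $K(B)=0$, and Theorem \ref{main} gives the equality of Galois groups.

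The Galois group over $\C(\PP)$ is transitive on the points of exact period $\ell$, because this already holds on the line of polynomials $x^d+v$ (\cite{Bou} for degree two, \cite{GO} in general). The second assertion follows.
\end{proof}

\section{On the loci $\mathscr S_{k,n}$}\label{limits}
We have not made the bound on $n$ explicit, and we have not treated the strictly preperiodic loci $\mathscr S_{k,n}$. Periodicity enters in two places: the closed curve $H_n$ is smooth, and the orbit points $x_j$ are units on it. For $k\geq1$, one would have to control the closure of $\mathscr S_{k,n}$ where the preperiod or the period drops, and find a substitute for \eqref{disc}. We expect an analogue of Theorem \ref{main} for fixed $n$ and large $k$, in which $Y_K$ marks an iterated preimage of a point of period $n$.

\end{document}
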